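\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Open Question}

\newcommand{\opt}{\operatorname{opt}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\down}{\operatorname{down}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\name}[1]{\textsc{#1}}

\begin{document}

\title{Finite choice, binary choice and finding paths without a map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the online choice of points from sets with at most $k$ elements, known as layered graph traversal or small set chasing. We show that its deterministic competitive ratio is exactly $D_k$, where $D_1=1$ and $D_{k+1}=2D_k+3+\sqrt{8D_k+8}$. This proves a conjecture of Coester and Tudose about a problem going back to Papadimitriou and Yannakakis. The exact ratio was previously known only for $k\le 3$. Our algorithm splits a choice among $k$ options into $k-1$ binary choices, and the analysis keeps count of where these are located.

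The algorithm needs no additive constant and also handles service costs. For $k\geq 2$, the ratio $D_k$ is already optimal in $\R^{k-1}$ with the maximum norm.
\end{abstract}

\maketitle

\section{Introduction}

Choosing one of at most $k$ options while information about them is still arriving is a basic task in two theories. In the Weihrauch lattice it is the principle of finite choice, which \name{Le Roux} and \name{Pauly} \cite{LP} treat as the search for a path through a tree with at most $k$ vertices per layer. In competitive analysis the same trees carry edge lengths, a wrong decision can be revoked by walking back, and one asks how far one has to walk. This is the layered graph traversal problem of \name{Papadimitriou} and \name{Yannakakis} \cite{PY}. It is equivalent to chasing sets of at most $k$ points in a metric space \cite{CL,FFKRRV}.

Our subject is the best competitive ratio that a deterministic algorithm can achieve for this problem. It is $9$ for $k=2$ \cite{PY,BCuR}. For general $k$, a line of work \cite{FFKRRV,Ramesh,Burley} led to the recent upper bound $O(2^k)$ of \name{Coester} and \name{Tudose} \cite{CT}, which is optimal up to a constant factor. The same authors proved the lower bound $D_k$ given by
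\[
D_1=1,\qquad D_{k+1}=2D_k+3+\sqrt{8D_k+8}.
\]
They matched it for $k=3$, and conjectured that it is tight for every $k$.

Our main result (Theorem \ref{theo:upper}) proves this conjecture: for every $k$ there is a deterministic algorithm whose cost never exceeds $D_k$ times the optimum.

Our analysis has a parallel in \cite[Section 3.1]{LP}, whose terminology we adopt. There, choice among $k$ points is reduced to $k-1$ binary choices by putting a token on each \emph{active} vertex, that is, on each vertex both of whose subtrees are still alive. The supply of tokens is fixed, and a token is released only when its vertex stops being active. We use a similar count quantitatively. As in \cite{CT}, each active vertex runs a doubling strategy. We let it compare not the true lengths of its two subtrees, but smaller \emph{effective} lengths, which behave well when tokens are released. The resulting error on a subtree is bounded in terms of the number of tokens it holds. Those tokens are unavailable in the rest of the tree, and the saving there pays for the error. Section \ref{sec:techniques} develops this technique, and Section \ref{sec:upper} applies it.

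Section \ref{sec:lower} contains a proof of the matching lower bound. The value of that bound is due to \cite{CT}. We include a proof to keep the paper self-contained, and arrange it so that each token uses one coordinate of $\R^{k-1}$. None of our proofs depends on an external result beyond K\H{o}nig's Lemma.

\subsection{Competitive ratios}

We recall the two problems. Algorithms are deterministic unless stated otherwise.

\begin{definition}[Small set chasing]
A metric space $(M,d)$ and a starting point $v_0\in M$ are fixed. Requests $S_1,\ldots,S_N\subseteq M$ with $1\le |S_t|\le k$ arrive one at a time. After seeing $S_t$, the algorithm picks some $v_t\in S_t$ and pays $d(v_{t-1},v_t)$. The least total cost of any such sequence of points is denoted by $\OPT$.
\end{definition}

\begin{definition}[Layered graph traversal]
A connected undirected graph with non-negative edge lengths has its vertices partitioned into layers $L_0,\ldots,L_N$, each of size at most $k$. Edges join consecutive layers only. The layer $L_0$ consists of the source, and $L_N$ of the target. The algorithm starts at the source and walks along edges until it reaches the target, paying the length of its walk. It learns $L_t$ and the edges between $L_{t-1}$ and $L_t$ when it first reaches $L_{t-1}$. The distance from source to target is denoted by $\OPT$, and we call $k$ the \emph{width}.
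\end{definition}

An algorithm is \emph{$\rho$-competitive} if there is a constant $\beta$ such that its cost is at most $\rho\cdot\OPT+\beta$ for all request sequences, respectively all graphs. It is \emph{strictly} $\rho$-competitive if we can take $\beta=0$. The \emph{competitive ratio} of a problem is the infimum of all $\rho$ for which there is a $\rho$-competitive algorithm.

The following constants are used throughout, for $i\ge1$:
\[
r_1=1,\qquad r_{i+1}=\sqrt{r_i^2+(r_i+1)^2},\qquad x_i=1+\frac1{r_i},\qquad \theta_i=\frac{r_i+1}{r_{i+1}^2}.
\]

\begin{observation}\label{obs:constants}\hfill
\begin{enumerate}
\item $r_{i+1}\ge r_i+1$, and hence $r_i\ge i$.
\item $r_{i+1}^2=r_i^2(1+x_i^2)$ and $r_i\theta_i=x_i/(1+x_i^2)$.
\item $0<\theta_{i+1}<\theta_i<1$.
\item $D_i=2r_i^2-1$.
\end{enumerate}
\end{observation}
\begin{proof}
The first item is clear, and the second follows from $r_ix_i=r_i+1$. The third follows from the first, since $\theta_i^{-1}=2r_i+(r_i+1)^{-1}$. For the last, $D_i=2r_i^2-1$ gives $\sqrt{8D_i+8}=4r_i$, so that $D_{i+1}=4r_i^2+4r_i+1=2r_{i+1}^2-1$.
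\end{proof}

\subsection{Online finite choice as a game on trees}

Both problems reduce to a game on trees. It is a variant of the evolving tree game of \name{Bubeck}, \name{Coester} and \name{Rabani} \cite{BCR22}, in which the tree may grow only at the position of the player.

\begin{definition}
\emph{Trees} are defined inductively. For a real $e\ge0$, the tree $[e]$ is a single edge of length $e$ from a root to a leaf. If $A$ and $B$ are trees, then $[e;A,B]=[e;B,A]$ consists of an edge of length $e$ from a root to a further vertex, at which the roots of $A$ and $B$ are attached. Vertices with two children are called \emph{active}.

We write $|T|$ for the number of leaves of $T$, and $h_T(p)$ for the distance from the root of $T$ to $p$. The minimum of $h_T(p)$ over all leaves $p$ is denoted by $\opt(T)$.
\end{definition}

A tree $T$ has $|T|-1$ active vertices. We think of each of them as holding one token.

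\begin{definition}[The game of width $k$]
A position is a pair $(T,p)$, where $|T|\le k$ and $p$ is a leaf of $T$. The game starts with $T=[0]$. In each step, the adversary turns $T$ into a tree $T'$ by one of the following \emph{moves}.
\begin{description}
\item[Extension] The edge ending at $p$ is prolonged beyond $p$ by some length $t\ge0$.
\item[Fork] Provided that $|T|<k$, two edges of length $0$ are attached to $p$.
\item[Deletion] Provided that $|T|\ge2$, an arbitrary leaf is removed together with its edge. The two remaining edges at its parent are merged.
\end{description}
The player then walks from $p$ to a leaf $q$ of $T'$, and the new position is $(T',q)$.
\end{definition}

One of $T$ and $T'$ contains the other, and the walk takes place in the larger one. It first leads towards the root and then away from it. We denote the length of the second part by $\down(p,q)$. When the game has reached the position $(T,p)$, the total distance walked is
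\begin{equation}\label{eq:distance}
2\sum\down\;-\;h_T(p),
\end{equation}
where the sum ranges over all steps so far. The passage to trees in the next proof is standard \cite{FFKRRV}.

\begin{proposition}\label{prop:reduction}
Suppose the player has a strategy in the game of width $k$ such that in every position $(T,p)$ reached, the total distance walked is at most $\rho\cdot\opt(T)$. Then there are strictly $\rho$-competitive algorithms for chasing sets of at most $k$ points in any metric space, and for traversing layered graphs of width $k$.
\end{proposition}
\begin{proof}
For set chasing, let $S_0=\{v_0\}$ and $d_t=d$. For graph traversal, let $d_t$ be the distance in the subgraph induced by $L_0\cup\ldots\cup L_t$, and let $S_t$ consist of those vertices of $L_t$ that are connected to the source in this subgraph.

We build a rooted tree $\mathcal U$ online, whose $t$-th layer is a copy of $S_t$. Write $h$ for the distance from its root. Each $v\in S_t$ is attached to some $u\in S_{t-1}$ minimizing $h(u)+d_t(u,v)$, by an edge of length $d_t(u,v)$. By induction, $h(v_N)\le\sum_t d_t(v_{t-1},v_t)$ for any choice of $v_t\in S_t$. This implies $\min_{v\in S_N}h(v)\le\OPT$. For graph traversal, take $v_t$ to be the first vertex of $L_t$ on a shortest path from source to target.

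Any walk in $\mathcal U$ can be followed in the original instance at no greater cost. So it suffices to walk to a vertex of each new layer of $\mathcal U$ as it appears, at total cost at most $\rho\min_{v\in S_N}h(v)$.

Whenever a layer is attached, we insert auxiliary vertices and edges of length $0$ above it. We do this so that every vertex has at most two children, and both edges have length $0$ if it has two. Call a vertex \emph{live} if it has a descendant in the latest layer, where each vertex counts as its own descendant. We maintain an antichain $P$ of vertices of $\mathcal U$ such that every vertex of the latest layer descends from a member of $P$. The tree $T$ of the game is the union of the paths from the root to $P$, with non-branching inner vertices suppressed and with a top edge of length $0$ if necessary. Initially $P$ consists of the root.

When a new layer appears, we first delete the members of $P$ that are no longer live, one at a time. Some member remains. Then, as long as the player's leaf $p$ is not in the new layer, we replace $p$ in $P$ by its live children and let the player respond. This is an extension if there is one live child, and a fork if there are two. The fork is legal, as an antichain of live vertices has at most $k$ members. No vertex is replaced twice, so the player reaches the new layer after finitely many steps.

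At the end, every vertex of $S_N$ descends from a leaf of $T$. Hence $\opt(T)\le\min_{v\in S_N}h(v)$, and the claim follows.
\end{proof}

\section{Accounting techniques}\label{sec:techniques}

By \eqref{eq:distance} and Observation \ref{obs:constants} (4), our aim is to bound $\sum\down$ by $r_k^2\opt(T)$. We give the whole tree the \emph{level} $k$, and lower the level by one below each active vertex. An active vertex whose two subtrees have level $i$ will use doubling with ratio $x_i$.

The delicate move is a deletion. It releases a token, and the subtree next to the deleted leaf rises by one level. All the doubling ratios in that subtree then change at once. The notions of this section are designed to make this harmless.

\subsection{Effective length}

We first define a modified minimum of two lengths, and a measure of the excess of one length over another.

\begin{definition}
Let $\mu_i:[0,\infty)^2\to[0,\infty)$ be the symmetric function given by
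\[
\mu_i(a,b)=\min\left\{b,\ \frac{b+x_ia}{1+x_i^2}\right\}\qquad\text{for }a\ge b.
\]
Let $\omega_i(a,b)=\min\{b,\ r_i(a-b)\}$ for $a\ge b$, and $\omega_i(a,b)=0$ for $a\le b$.
\end{definition}

Both minima are attained by their first entry precisely when $a\ge x_ib$.

\begin{observation}\label{obs:mu}\hfill
\begin{enumerate}
\item $\mu_i$ is non-decreasing in both arguments, and $x_i^{-1}\min\{a,b\}\le\mu_i(a,b)\le\min\{a,b\}$.
\item $\mu_{i+1}-\mu_i\ge\theta_{i+1}(\omega_{i+1}-\omega_i)\ge0$.
\end{enumerate}
\end{observation}
\begin{proof}
The function $\mu_i$ is continuous, and it is monotone on either side of the diagonal. The lower bound follows from $(1+x_i)/(1+x_i^2)\ge1/x_i$. This shows (1).

For (2), let $a\ge b$ first. By Observation \ref{obs:constants} (2),
\[
b-\frac{b+x_ia}{1+x_i^2}=r_i\theta_i(x_ib-a)=\theta_i\bigl(b-r_i(a-b)\bigr).
\]
Therefore $\mu_i=b-\theta_i(b-\omega_i)$ at $(a,b)$. As $\theta_i\ge\theta_{i+1}$ and $\omega_i\le\omega_{i+1}\le b$, we obtain
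\[
\mu_{i+1}-\mu_i=\theta_i(b-\omega_i)-\theta_{i+1}(b-\omega_{i+1})\ge\theta_{i+1}(\omega_{i+1}-\omega_i)\ge0 .
\]
For $a<b$, both $\omega_i$ and $\omega_{i+1}$ vanish, and $\mu_{i+1}\ge\mu_i$ follows by symmetry.
\end{proof}

\begin{definition}[Effective length and reserve]
For $|T|\le i$ and a leaf $p$ of $T$, we define the \emph{effective length} $\ell_i(T)$ and the \emph{reserve} $R_i(T,p)$ recursively. Let $\ell_i([e])=e$ and $R_i([e],p)=0$. For $T=[e;A,B]$ with $|T|\le i+1$ and $p$ in $A$, let
\begin{align*}
\ell_{i+1}(T)&=e+\mu_i\bigl(\ell_i(A),\ell_i(B)\bigr),\\
R_{i+1}(T,p)&=R_i(A,p)+|B|\cdot\omega_i\bigl(\ell_i(A),\ell_i(B)\bigr).
\end{align*}
\end{definition}

Both quantities are non-negative. Lengthening the top edge of $T$ by $e$ adds $e$ to $\ell_i(T)$ and does not affect $R_i(T,p)$. The reserve is the amount the player has put aside for future changes of side.

\begin{example}
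The tree $T=[0;[1],[1]]$ has $\opt(T)=1$, but $\ell_2(T)=3/5$ and $\ell_3(T)\approx0.79$. For $T'=[0;[1],[2]]$, we find $\ell_i(T')=1$ for all $i\ge2$. In general, balanced trees are undervalued, and less so at higher levels.
\end{example}

\begin{proposition}\label{prop:monotone}
Let $|T|\le i$.
\begin{enumerate}
\item $\ell_i(T)\le\ell_{i+1}(T)\le\opt(T)$.
\item If $T'$ arises from $T$ by a move and $|T'|\le i$, then $\ell_i(T)\le\ell_i(T')$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first item follows from Observation \ref{obs:mu} by induction on $T$.

We also use induction for the second. If $T=[e]$, an extension does not decrease the effective length, and a fork leaves it unchanged. Now let $T=[e;A,B]$. If $T'=[e;A',B]$ for a move taking $A$ to $A'$, the claim follows from the induction hypothesis and the monotonicity of $\mu_{i-1}$. Up to symmetry, the only other case is that $A$ is a single edge and gets deleted. Then (1) and Observation \ref{obs:mu} (1) give
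\[
\ell_i(T')=e+\ell_i(B)\ge e+\ell_{i-1}(B)\ge\ell_i(T).\qedhere
\]
\end{proof}

Effective lengths have a price, because the player still has to walk the true lengths. The next proposition bounds this price. Entering a tree costs at most its effective length, plus the same amount again for each token it holds.

\begin{proposition}[Entering]\label{prop:entering}
If $|T|\le i$, then $T$ has a leaf $q$ with $R_i(T,q)=0$ and $h_T(q)\le|T|\cdot\ell_i(T)$.
\end{proposition}
\begin{proof}
This is clear for $T=[e]$. For the induction step, consider $T=[e;A,B]$ at level $i+1$, with $a=\ell_i(A)\le b=\ell_i(B)$. Let $q$ be the leaf of $A$ provided by the induction hypothesis. As $\omega_i(a,b)=0$, we have $R_{i+1}(T,q)=0$.

From $|A|\le i\le r_i$ we get $|A|x_i\le|A|+1\le|T|$. Using Observation \ref{obs:mu} (1), we conclude
\[
h_T(q)\le e+|A|\,a\le e+|A|\,x_i\,\mu_i(a,b)\le|T|\cdot\ell_{i+1}(T).\qedhere
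\]
\end{proof}

\subsection{Token technique}

Consider a subtree at level $i$ of a tree in the game. Suppose that $s$ tokens are held by the subtrees branching off the path from the root to it. Then it has at most $i-s$ leaves. We will show that it can be served at the reduced rate
\[
\gamma_{i,s}=r_i(r_i-s)\qquad(0\le s\le i-1)
\]
per unit of effective length. Note that $\gamma_{i,s}\ge1$, since $r_i\ge i$. We begin with the calculation for a single active vertex.

\begin{lemma}[Binary choice]\label{lemma:binary}
Let $s\ge0$ and $n\ge1$ be integers with $s+n\le i$. Put $\gamma=\gamma_{i+1,s}$, $\gamma'=\gamma_{i,s+n-1}$ and $\psi=\gamma\mu_i-n\omega_i$.
\begin{enumerate}
\item $\psi$ is non-decreasing in both arguments, and $\psi(a,b)=(\gamma-n)b$ for $a\ge x_ib$.
\item If $a\le a'\le x_ib$, then $\psi(a',b)-\psi(a,b)\ge\gamma'(a'-a)$.
\item If $i\ge2$, then $\gamma\mu_{i-1}-n\omega_{i-1}\le\psi$.
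\end{enumerate}
\end{lemma}
\begin{proof}
As $r_i+1\le r_{i+1}$, we have $\gamma\theta_i=(r_i+1)(1-s/r_{i+1})\ge r_i+1-s$. Hence
\begin{equation}\label{eq:rate1}
r_i(\gamma\theta_i-n)\ge r_i\bigl(r_i-(s+n-1)\bigr)=\gamma'>0.
\end{equation}
In particular, $\gamma>\gamma\theta_i>n$. Moreover, Observation \ref{obs:constants} (2) gives
\begin{equation}\label{eq:rate2}
\gamma\ge\frac{\gamma}{1+x_i^2}=r_i^2\left(1-\frac{s}{r_{i+1}}\right)\ge r_i(r_i-s)\ge\gamma'.
\end{equation}
The function $\psi$ is continuous, and it is linear on each of four sectors:
\[
\psi(a,b)=
\begin{cases}
\gamma a & \text{if } x_ia\le b,\\[2pt]
\gamma\,\dfrac{a+x_ib}{1+x_i^2} & \text{if } a\le b\le x_ia,\\[8pt]
\gamma\,\dfrac{b+x_ia}{1+x_i^2}-nr_i(a-b) & \text{if } b\le a\le x_ib,\\[8pt]
(\gamma-n)b & \text{if } x_ib\le a.
\end{cases}
\]
In all four sectors the coefficient of $b$ is non-negative. The coefficient of $a$ is at least $\gamma'$ in the first two by \eqref{eq:rate2}. In the third it equals $r_i(\gamma\theta_i-n)$, which is at least $\gamma'$ by \eqref{eq:rate1}. In the fourth it is $0$. This proves (1) and (2).

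For (3), Observation \ref{obs:mu} (2) yields
\[
\gamma(\mu_i-\mu_{i-1})\ge\gamma\theta_i(\omega_i-\omega_{i-1})\ge n(\omega_i-\omega_{i-1}).\qedhere
\]
\end{proof}

The next lemma lifts a response from a subtree to the tree above it. It covers both a move of the adversary (where $j=i$) and a rise in level (where $j=i-1$).

\begin{lemma}[Passing an active vertex]\label{lemma:passing}
Let $T=[e;A,B]$, let $p$ be a leaf of $A$, and let $n=|B|$. Let $T'=[e;A',B']$ either be equal to $T$, or arise from the position $(T,p)$ by a move inside $A$ or inside $B$. Let $j\in\{i-1,i\}$ and $s\ge0$, and assume that $|T|\le j+1$, $|T'|\le i+1$ and $s+n\le i$. If $A'$ has a leaf $q$ with
\[
\down(p,q)+R_i(A',q)-R_j(A,p)\le\gamma_{i,s+n-1}\bigl(\ell_i(A')-\ell_j(A)\bigr),
\]
then $T'$ has a leaf $q'$ with
\[
\down(p,q')+R_{i+1}(T',q')-R_{j+1}(T,p)\le\gamma_{i+1,s}\bigl(\ell_{i+1}(T')-\ell_{j+1}(T)\bigr).
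\]
\end{lemma}
\begin{proof}
Let $\gamma,\gamma',\psi$ be as in Lemma \ref{lemma:binary}. Write $a=\ell_j(A)$, $b=\ell_j(B)$, $a'=\ell_i(A')$ and $b'=\ell_i(B')$. Proposition \ref{prop:monotone} gives $a\le a'$ and $b\le b'$. As forks occur only at $p$, we have $|B'|\le n$.

The right-hand side of the claim is $\Delta=\gamma\mu_i(a',b')-\gamma\mu_j(a,b)$. By Lemma \ref{lemma:binary} (1), and by (3) if $j=i-1$, we know that
\[
\gamma\mu_j(a,b)-n\omega_j(a,b)\le\psi(a,b)\le\psi(a,b').
\]
Consequently,
\begin{equation}\label{eq:delta}
\Delta\ge\bigl(\psi(a',b')-\psi(a,b')\bigr)+n\omega_i(a',b')-n\omega_j(a,b).
\end{equation}

{\bf Situation 1}: $a'\le x_ib'$. We stay on the same side and take $q'=q$. By Lemma \ref{lemma:binary} (2), the first summand in \eqref{eq:delta} is at least $\gamma'(a'-a)$. The assumption on $q$ then gives
\begin{align*}
\Delta&\ge\down(p,q)+\bigl(R_i(A',q)+|B'|\,\omega_i(a',b')\bigr)-\bigl(R_j(A,p)+n\omega_j(a,b)\bigr)\\
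&=\down(p,q)+R_{i+1}(T',q)-R_{j+1}(T,p).
\end{align*}

{\bf Situation 2}: $a'>x_ib'$. We change sides, and let $q'$ be the leaf of $B'$ given by Proposition \ref{prop:entering} at level $i$. Since $b'<a'$, we have $R_{i+1}(T',q')=R_i(B',q')=0$. Furthermore,
\[
\down(p,q')=h_{B'}(q')\le nb'=n\omega_i(a',b').
\]
The first summand in \eqref{eq:delta} is non-negative, and $n\omega_j(a,b)\le R_{j+1}(T,p)$. Hence $\Delta\ge\down(p,q')-R_{j+1}(T,p)$, as required.
\end{proof}

We can now deal with the release of a token. When a tree rises by one level, the gain in effective length covers all adjustments the player has to make.

\begin{corollary}[Rising]\label{corr:rising}
Let $s\ge0$ and $|T|\le i-s$. For every leaf $p$ of $T$ there is a leaf $q$ of $T$ with
\[
\down(p,q)+R_{i+1}(T,q)-R_i(T,p)\le\gamma_{i+1,s}\bigl(\ell_{i+1}(T)-\ell_i(T)\bigr).
\]
\end{corollary}
\begin{proof}
We use induction on $|T|$, for all $i$ and $s$ simultaneously. For $T=[e]$ both sides vanish. Let $T=[e;A,B]$ with $p$ in $A$, and let $n=|B|$. Then $1\le|A|\le(i-1)-(s+n-1)$. So $s+n\le i$, and the induction hypothesis applies to $A$ with the parameters $i-1$ and $s+n-1$. It provides the premise of Lemma \ref{lemma:passing} for $T'=T$ and $j=i-1$. The conclusion of that lemma is our claim.
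\end{proof}

\section{Upper bounds for online finite choice}\label{sec:upper}

We now assemble the strategy. Table \ref{table:values} lists the first values of its ratio.

\begin{table}[htbp]
\centering
\begin{tabular}{c|ccccc}
$k$ & 1 & 2 & 3 & 4 & 5\\\hline
$r_k^2$ & 1 & 5 & 15.47 & 39.81 & 93.24\\
$D_k$ & 1 & 9 & 29.94 & 78.62 & 185.48
\end{tabular}
\medskip
\caption{The competitive ratios, rounded to two decimals}
\label{table:values}
\end{table}

\subsection{Application of the token technique}

\begin{proposition}\label{prop:step}
Let $T'$ arise from the position $(T,p)$ by a move. Let $s\ge0$, and assume $|T|,|T'|\le i-s$. Then $T'$ has a leaf $q$ with
\[
\down(p,q)+R_i(T',q)-R_i(T,p)\le\gamma_{i,s}\bigl(\ell_i(T')-\ell_i(T)\bigr).
\]
\end{proposition}
\begin{proof}
We use induction on $|T|$, for all $i$ and $s$ simultaneously. Let $T=[e]$. For an extension by $t$ the claim reads $t\le\gamma_{i,s}t$, which is true. For a fork both sides vanish.

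Now let $T=[e;A,B]$ with $p$ in $A$. We denote the level of $T$ by $i+1$, so that the assumption reads $|T|,|T'|\le i+1-s$. With $n=|B|$, counting leaves gives
\begin{equation}\label{eq:tokens}
1\le|A|\le i-(s+n-1).
\end{equation}
In particular, $s+n\le i$. There are four cases.

\emph{The move takes place inside $A$, and $T'=[e;A',B]$.} Then \eqref{eq:tokens} holds for $A'$, too. We apply the induction hypothesis to $A$ with the parameters $i$ and $s+n-1$, and then Lemma \ref{lemma:passing} with $j=i$.

\emph{A leaf of $B$ is deleted, and $|B|\ge2$.} We apply Lemma \ref{lemma:passing} with $j=i$ and $A'=A$. Its premise holds for $q=p$.

\emph{The tree $B$ is a single edge, and is deleted.} Then $T'$ is $A$ with its top edge lengthened by $e$, and $|A|\le i-s$. Let $q$ be the leaf that Corollary \ref{corr:rising} provides for $A$ and $p$. We have $R_{i+1}(T,p)\ge R_i(A,p)$ and $\ell_{i+1}(T)\le e+\ell_i(A)$. Therefore
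\begin{align*}
\down(p,q)+R_{i+1}(T',q)-R_{i+1}(T,p)
&\le\down(p,q)+R_{i+1}(A,q)-R_i(A,p)\\
&\le\gamma_{i+1,s}\bigl(\ell_{i+1}(A)-\ell_i(A)\bigr)\\
&\le\gamma_{i+1,s}\bigl(\ell_{i+1}(T')-\ell_{i+1}(T)\bigr).
\end{align*}

\emph{The tree $A=[a]$ is a single edge, and is deleted.} Then $T'$ is $B$ with its top edge lengthened by $e$. Put $b=\ell_i(B)$ and $b'=\ell_{i+1}(B)$, so that $b\le b'$. Let $q$ be the leaf of $B$ given by Proposition \ref{prop:entering} at level $i+1$. Then $R_{i+1}(T',q)=0$ and $\down(p,q)=h_B(q)\le nb'$, while $R_{i+1}(T,p)=n\omega_i(a,b)$. With $\gamma$ and $\psi$ as in Lemma \ref{lemma:binary}, part (1) of that lemma gives
\[
\gamma\mu_i(a,b)-n\omega_i(a,b)=\psi(a,b)\le\psi\bigl(\max\{a,x_ib'\},b'\bigr)=(\gamma-n)b'.
\]
Rearranging, we obtain
\[
nb'-n\omega_i(a,b)\le\gamma\bigl(b'-\mu_i(a,b)\bigr)=\gamma_{i+1,s}\bigl(\ell_{i+1}(T')-\ell_{i+1}(T)\bigr),
\]
which proves the claim.
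\end{proof}

\begin{corollary}\label{corr:strategy}
In the game of width $k$, let the player respond to a move from $(T,p)$ to $T'$ by walking to a leaf $q$ that minimizes $\down(p,q)+R_k(T',q)$. Then in every position $(T,p)$ reached, the total distance walked is at most $D_k\cdot\opt(T)$.
\end{corollary}
\begin{proof}
Every response satisfies the inequality of Proposition \ref{prop:step} for $i=k$ and $s=0$, where $\gamma_{k,0}=r_k^2$. Effective length and reserve are both $0$ in the initial position. Summing over all steps and using Proposition \ref{prop:monotone} (1), we find
\[
\sum\down\le r_k^2\,\ell_k(T)-R_k(T,p)\le r_k^2\opt(T).
\]
As $h_T(p)\ge\opt(T)$, the distance \eqref{eq:distance} is at most $(2r_k^2-1)\opt(T)=D_k\opt(T)$.
\end{proof}

\begin{theorem}\label{theo:upper}
For every $k\ge1$ there are deterministic strictly $D_k$-competitive algorithms for traversing layered graphs of width $k$, and for chasing sets of at most $k$ points in an arbitrary metric space.
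\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:reduction} to the strategy of Corollary \ref{corr:strategy}.
\end{proof}

\subsection{Beyond movement costs}

In a metrical task system, the requests are functions $f_t:M\to[0,\infty]$, and picking $v_t$ costs $d(v_{t-1},v_t)+f_t(v_t)$. Set chasing is the case where only the values $0$ and $\infty$ occur. The usual reduction to layered graphs (cf.~\cite{ACEPS}) transfers our bound.

\begin{corollary}\label{corr:tasks}
If every $f_t$ is finite at no more than $k$ points, and at one point at least, then there is a deterministic strictly $D_k$-competitive algorithm.
\end{corollary}
\begin{proof}
In the proof of Proposition \ref{prop:reduction}, let $S_t$ be the set where $f_t$ is finite, and let $d_t(u,v)=d(u,v)+f_t(v)$. The path in $\mathcal U$ from a vertex $u\in S_{t-1}$ to a vertex $v\in S_t$ contains the edge above $v$. By the triangle inequality, its length is at least $d(u,v)+f_t(v)$. The rest of that proof is unchanged, and Corollary \ref{corr:strategy} applies.
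\end{proof}

In particular, any $k$ online algorithms for a metrical task system can be combined deterministically, at no more than $D_k$ times the cost of the best way of switching between them in hindsight. For this, set $f_t$ to $\infty$ outside of their $k$ current states.

\section{Optimality in dimension \texorpdfstring{$k-1$}{k-1}}\label{sec:lower}

We now prove the lower bound of \name{Coester} and \name{Tudose} \cite{CT}, in a form that fits into $\R^{k-1}$. The recursive scheme goes back to \cite{FFKRRV}. The adversary spends one token on a choice between two sides, and uses all others on the side where the algorithm currently is.

We equip $\R^k$ with the maximum norm. The last coordinate of a point $v$ is called its \emph{height} and denoted by $\hgt(v)$. It serves for bookkeeping and will be dropped at the end.

\begin{definition}
A \emph{$(k,\rho)$-round} is a strategy of the adversary for set chasing in $\R^k$, starting from $S_0=\{0\}$. It chooses each request, of size at most $k$, as a function of the points picked by the algorithm so far. We require the following.
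\begin{enumerate}
\item For every $v\in S_t$ with $t\ge1$ there is some $u\in S_{t-1}$ with $\|v-u\|=\hgt(v)-\hgt(u)$.
\item Every play is finite. It ends with a request $\{v\}$ such that $\hgt(v)\ge1$, and the algorithm pays at least $\rho\cdot\hgt(v)$ in total.
\end{enumerate}
\end{definition}

By (1), all heights are non-negative, and $\OPT$ is at most the final height. The algorithm has at most $k$ options in each step. So by (2) and K\H{o}nig's Lemma, a round has only finitely many plays, and the heights occurring in it are bounded.

\begin{lemma}\label{lemma:round}
Let $\rho\ge1$ and $1\le\rho'<2\rho+3+\sqrt{8\rho+8}$. If there is a $(k,\rho)$-round, then there is a $(k+1,\rho')$-round. All points requested in it have the form $(w,\pm y,y)$ with $w\in\R^{k-1}$ and $y\ge0$.
\end{lemma}
\begin{proof}
Let $H$ bound the heights in the given round. The two maps $\R^k\to\R^{k+1}$ given by $(w,y)\mapsto(w,\pm y,y)$ are linear, isometric and preserve heights. We call their images the two \emph{sides}. Points of heights $y,y'\ge0$ on different sides have distance at least $y+y'$.

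The first request consists of the two points $(0,\pm1,1)$. The algorithm picks one of them, and the other is \emph{parked}. The play continues in phases $1,2,\ldots$ During a phase, the adversary plays one copy of the given round after another on the side of the algorithm. Each copy is translated so as to start at the current position of the algorithm. The parked point is added to every request. The phase ends when the algorithm picks the parked point. The copy in progress is then abandoned. An arbitrary point of the latest request on the side just left becomes the new parked point, and the next phase begins.

The adversary also applies the following stopping rule after each response. If the total cost so far is at least $\rho'\hgt(v)$ for some $v$ in the latest request, it requests $\{v\}$ and stops.

All requests have at most $k+1$ points, all requested points have height at least $1$, and condition (1) is inherited from the given round. It remains to show that every play stops. Assume that some play does not.

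Every phase of this play is finite. Otherwise infinitely many copies would be completed in it, each costing at least $1$, and the stopping rule would apply to the parked point.

Let $y_n$ be the height of the point parked at the end of phase $n$, let $y_{-1}=y_0=1$, and put $Y_n=y_0+\ldots+y_n$. In phase $n$, the algorithm starts at height $y_{n-2}$, and the parked point has height $y_{n-1}$. The completed copies take the algorithm to some height $y\ge y_n-H$, at a cost of at least $\rho(y-y_{n-2})$. Getting from there to the parked point costs at least $y+y_{n-1}$. So phase $n$ costs at least $y_{n-1}$, and also at least
\[
\rho(y_n-y_{n-2})+y_n+y_{n-1}-(\rho+1)H.
\]
The stopping rule does not apply at the end of phase $n$, so the total cost at that moment is less than $\rho'y_{n-1}$. Summing each of the two estimates over the phases gives
\begin{equation}\label{eq:growth}
Y_{n-1}<\rho'y_{n-1}
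\end{equation}
and
\begin{equation}\label{eq:phases}
\rho(y_n+y_{n-1})+Y_n+Y_{n-1}<\rho'y_{n-1}+2\rho+1+n(\rho+1)H.
\end{equation}
By \eqref{eq:growth}, we have $y_n>Y_n/\rho'$, and hence $Y_n>(1+1/\rho')Y_{n-1}$. Thus $Y_n$ and $y_n$ grow at least exponentially.

Fix $z$ with $\max\{\rho',2\rho+3\}<z<2\rho+3+\sqrt{8\rho+8}$. For all large $n$, the right-hand side of \eqref{eq:phases} is at most $zy_{n-1}$. Substituting $y_m=Y_m-Y_{m-1}$, we obtain
\[
(\rho+1)Y_n+(z-\rho)Y_{n-2}\le(z-1)Y_{n-1}.
\]
The inequality between the arithmetic and geometric means turns this into
\[
\frac{Y_n}{Y_{n-1}}\le\kappa\,\frac{Y_{n-1}}{Y_{n-2}},\qquad\text{where }\kappa=\frac{(z-1)^2}{4(\rho+1)(z-\rho)}.
\]
Our choice of $z$ ensures
\[
(z-1)^2-4(\rho+1)(z-\rho)=(z-2\rho-3)^2-(8\rho+8)<0,
\]
so $\kappa<1$. Then $Y_n/Y_{n-1}$ tends to $0$, although $(Y_n)$ is increasing. This is a contradiction.
\end{proof}

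\begin{theorem}\label{theo:lower}
Let $k\ge2$ and $\rho<D_k$. No deterministic algorithm is $\rho$-competitive for chasing sets of at most $k$ points in $(\R^{k-1},\|\cdot\|_\infty)$, or for traversing layered graphs of width $k$.
\end{theorem}
\begin{proof}
We may assume $\rho\ge1$. Choose $\rho'$ with $\rho<\rho'<D_k$. The single request $\{1\}$ is a $(1,1)$-round. The map $u\mapsto2u+3+\sqrt{8u+8}$ is continuous, so repeated use of Lemma \ref{lemma:round} yields a $(k,\rho')$-round.

In this round, the last coordinate of every point is the absolute value of the preceding one. Dropping the last coordinate therefore preserves all distances. After scaling by a factor $\lambda>0$, every algorithm pays at least $\rho'L$ on some instance with $\OPT\le L$, where $L\ge\lambda$. For large $\lambda$, this exceeds $\rho\cdot\OPT$ by more than any given constant.

For graph traversal, use the requests as layers, and join all points of consecutive layers by edges whose lengths are their distances. The vertices at which a traversal algorithm first reaches the successive layers are the choices of a set chasing algorithm with no greater cost. The distance from source to target is at most the optimal cost of set chasing. So the same bound applies.
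\end{proof}

\begin{corollary}
For every $k\ge2$, the following problems have deterministic competitive ratio exactly $D_k$:
\begin{enumerate}
\item Traversing layered graphs of width $k$.
\item Chasing sets of at most $k$ points in general metric spaces.
\item Chasing sets of at most $k$ points in $(\R^{k-1},\|\cdot\|_\infty)$.
\item Metrical task systems on general metric spaces, with tasks as in Corollary \ref{corr:tasks}.
\end{enumerate}
\end{corollary}
\begin{proof}
The upper bounds are Theorem \ref{theo:upper} and Corollary \ref{corr:tasks}. The lower bounds follow from Theorem \ref{theo:lower}.
\end{proof}

We do not know whether each token needs a coordinate of its own.

\begin{question}
Let $k\ge3$. Is the competitive ratio of chasing sets of at most $k$ points in $(\R^{k-2},\|\cdot\|_\infty)$ strictly smaller than $D_k$?
\end{question}

\section{Some related work}

The first bounds for arbitrary width are due to \name{Fiat}, \name{Foster}, \name{Karloff}, \name{Rabani}, \name{Ravid} and \name{Vishwanathan} \cite{FFKRRV}, who placed the deterministic ratio between $\Omega(2^k)$ and $O(9^k)$. \name{Ramesh} \cite{Ramesh} lowered the upper bound to $O(k^32^k)$, and \name{Burley} \cite{Burley} obtained $O(k2^k)$ with the generalized work function algorithm.

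The closest predecessor of the present paper is \cite{CT}. The sequence $D_k$, the conjecture that it is optimal, and the plan of nesting doubling strategies along the tree all come from there. Our additions are the effective length, the weighting of the reserve by numbers of leaves, and the reduced rates $\gamma_{i,s}$. A leaf count resembling the token count of \cite{LP} enters through Proposition \ref{prop:entering} and inequality \eqref{eq:tokens}. In particular, our proof needs a bound on the number of active vertices, and not merely on how deeply they are nested.

Finite choice is also linked to convex choice in \cite{LP}, where $k$ points become the vertices of a simplex of dimension $k-1$. In the online setting, a point of that simplex is a probability distribution on the request, so this passage corresponds to randomization. It changes the picture considerably. Against an oblivious adversary, the ratio drops to $\Theta(k^2)$ by the results of \name{Bubeck}, \name{Coester} and \name{Rabani} \cite{BCR22,BCR23}. Their lower bound construction for small sets was recently carried over to convex body chasing by \name{Christianson} \cite{Christianson}.

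Randomization does not help against an adaptive offline adversary in the sense of \cite{BBKTW}. Indeed, the guarantee of a round in Section \ref{sec:lower} holds for every single play, so the ratio in that model is $D_k$, too. An adaptive \emph{online} adversary has to serve its own requests as it issues them. Our upper bound still applies to it, but our proof of the lower bound does not.

\begin{question}
What is the exact randomized competitive ratio of chasing sets of at most $k$ points against an adaptive online adversary?
\end{question}

\end{document}
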